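\documentclass[a4paper,UKenglish,cleveref]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{amsmath,amssymb}

\title{Optimal embeddings of graphs of bounded bandwidth or bounded local density}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\keywords{Bandwidth, local density, linear growth, metric embeddings, distortion}
\ccsdesc[500]{Theory of computation~Random projections and metric embeddings}

\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{opquestion}{Open question}
\DeclareMathOperator{\bw}{\mathsf{bw}}
\DeclareMathOperator{\ld}{\mathsf{ld}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hX}{\widehat{X}}

\begin{document}
\maketitle

\begin{abstract}
We prove that every connected graph of bandwidth $k$ embeds into $\ell_p$ with distortion $O(\log k)$ and dimension $O(\log k)$. For every fixed $p<\infty$, this distortion is optimal, and so is the dimension at this distortion. The best previous bounds on the distortion were polynomial in $k$.

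The proof only needs balls of radius $r$ to have at most $kr$ vertices. It shows that, in Bourgain's embedding theorem, the number of points can be replaced by the local density.
\end{abstract}

\section{Introduction}

The \emph{bandwidth} $\bw(G)$ of a graph $G$ is the least $k$ for which the vertices can be given distinct integer labels that differ by at most $k$ along every edge. Graphs in this paper are finite, connected and unweighted, and carry their shortest-path metric $d$. Writing $B(x,r)$ for the closed ball of radius $r$ around $x$, the \emph{local density} of $G$ is
$$\ld(G)=\max_{x\in V(G),\ r\geq 1}\frac{|B(x,r)|-1}{2r}.$$
Clearly $\ld(G)\leq\bw(G)<|V(G)|$. Graphs of bounded local density are also known as graphs of \emph{linear growth}.

A map $f$ from a metric space to a normed space has \emph{distortion} at most $\Delta$ if, after rescaling, $d(x,y)\leq\|f(x)-f(y)\|\leq\Delta\, d(x,y)$ for all $x,y$. Bourgain \cite{Bourgain} proved that every $n$-point metric space embeds into $\ell_2$ with distortion $O(\log n)$. Abraham, Bartal, and Neiman \cite{ABN} achieved the same distortion in dimension $O(\log n)$, in every $\ell_p$.

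For graphs of bandwidth $k$, the distortion can be bounded independently of $n$ \cite{CGM,BCMN,AFGN}. However, the best known bound for $\ell_1$ and $\ell_2$ is $O(\sqrt{k})$, while the lower bound given by expanders is $\Omega(\log k)$. This exponential gap is the subject of the paper.

\begin{question}\label{q:main}
What distortion is needed to embed graphs of bandwidth $k$ into $\ell_p$? Can it be achieved in low dimension?
\end{question}

\paragraph*{Main contributions}

We answer Question~\ref{q:main} up to constant factors, for every fixed $p<\infty$. The upper bound holds under the weaker assumption of bounded local density. Throughout, $k\geq2$ and logarithms are in base $2$.

\begin{theorem}\label{thm:graphs}
Every graph $G$ with $\ld(G)\leq k$, and in particular every graph with $\bw(G)\leq k$, admits a map to $\R^{O(\log k)}$ which has distortion $O(\log k)$ in the $\ell_p$ norm for every $1\leq p\leq\infty$. The implied constants are absolute.
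\end{theorem}

For fixed $p<\infty$, the distortion cannot be improved, and the dimension cannot be improved at this distortion (\cref{prop:lower}).

We deduce \cref{thm:graphs} from a statement on weighted metric spaces. A \emph{$k$-linear space} is a finite metric space $(X,d)$ with positive weights $\mu$ on its points, in which distinct points are at distance at least $1$ and, for every $x\in X$,
\begin{equation}\label{eq:linear}
\mu(B(x,r))\geq r\quad\text{for }0<r\leq\operatorname{diam}X,\qquad\qquad \mu(B(x,r))\leq kr\quad\text{for }r\geq1.
\end{equation}

\begin{theorem}\label{thm:main}
For every $k$-linear space $X$, there are $N=O(\log k)$ functions $f_1,\dots,f_N:X\to\R$, each $1$-Lipschitz, such that
$$\sum_{i=1}^N|f_i(x)-f_i(y)|\geq d(x,y)\qquad\text{for all }x,y\in X.$$
\end{theorem}

After scaling, every $n$-point metric space is a subspace of a $9n$-linear space. Hence \cref{thm:main} contains the bounds of \cite{Bourgain,ABN} quoted above. It also extends to Ahlfors $1$-regular spaces (\cref{cor:ahlfors}).

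As usual, we separate pairs of points one distance scale at a time. The difficulty is that the number of scales is not bounded in terms of $k$, and each scale may add to the Lipschitz constant. We therefore limit the range of scales on which a function acts, by making it constant on small balls where enough finer functions are already at work. Most of the proof shows that these balls are too sparse to carry a path, so that this flattening does not destroy the separation.

\paragraph*{Related literature}

\subparagraph{Bandwidth and distortion.}
Carroll, Goel, and Meyerson \cite{CGM} embedded graphs of bandwidth $k$ into $\ell_1$ with distortion exponential in $k$. Bartal, Carroll, Meyerson, and Neiman \cite{BCMN} obtained distortion polynomial in $k$ and dimension $O(\log k)$, in every $\ell_p$. Abraham, Filtser, Gupta, and Neiman \cite{AFGN} obtained distortion $O(k^{\min(1/p,1/2)})$ for graphs of pathwidth $k$, and hence for graphs of bandwidth $k$.

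\subparagraph{Linear growth.}
Graphs of linear growth can have arbitrarily large pathwidth, as suitably subdivided binary trees show. The results above therefore do not apply to them. They have bounded treewidth \cite{Campbell}, so a recent preprint \cite{OpenAI} bounds their $\ell_1$ distortion by some function of the local density. They are also doubling, which gives Euclidean distortion $O(\sqrt{\log k\log n})$ \cite{KLMN}. Bounded treewidth and doubling together do not bound the Euclidean distortion, as shown by the Laakso graphs \cite{Laakso,GKL}.

\subparagraph{Techniques.}
Indexing functions by the volume of balls is the \emph{measured descent} of Krauthgamer, Lee, Mendel, and Naor \cite{KLMN}. We index by volume divided by radius instead. This quantity has only $O(\log k)$ orders of magnitude, but it is not monotone in the radius, which is why flattening is needed. We use the random partitions of Calinescu, Karloff, and Rabani \cite{CKR}, analysed by volume ratios as in \cite{FRT,MN}. Adding distant scales in one coordinate goes back to Assouad \cite{Assouad}. Our use of random bits and of the local lemma to control the dimension follows \cite{GKL,ABN,ABNdim}. Finally, \cref{lem:packing} is a Carleson packing estimate, of the kind used in the theory of quantitative rectifiability \cite{Jones,DS,Schul}. We prove it from scratch.

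\paragraph*{Organisation of the paper}

In \cref{sec:prelim}, we split pairs of points into two kinds, expanding and steady.
In \cref{sec:expanding}, we separate the expanding pairs by a random construction.
In \cref{sec:steady}, we separate the steady pairs by a greedy construction.
In \cref{sec:coro}, we deduce \cref{thm:main} and its consequences.
In \cref{sec:lower}, we recall the matching lower bounds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Standard tools}

We use the following facts. See \cite{AS} for the last two.
\begin{itemize}
\item \emph{Vitali's lemma.} Every finite family of balls in a metric space has a subfamily of pairwise disjoint balls such that each ball of the family is contained in the threefold enlargement of a ball of the subfamily.
\item \emph{Chernoff's bound.} A sum $Z$ of independent indicator variables satisfies $\Pr(Z<\mathbb{E}Z/2)\leq e^{-\mathbb{E}Z/8}$.
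\item \emph{The local lemma.} Consider finitely many events determined by independent random variables. Suppose that each has probability at most $q$ and shares variables with at most $b$ of the events, itself included. If $eqb\leq1$, then with positive probability none of them occurs.
\end{itemize}

The pseudometric obtained from $d$ by \emph{collapsing} a family of subsets of $X$ is the shortest-path distance in the complete graph on $X$ with the following lengths. An edge $uv$ is \emph{free}, and has length $0$, if $u$ and $v$ lie in a common set of the family. Otherwise it has length $d(u,v)$. This pseudometric is at most $d$.

\subsection{Scales, levels, and pairs}

Until the end of the proof of \cref{thm:main}, we fix a $k$-linear space $X$ with at least two points, and the constants
$$\eps=1/100,\qquad M=2^{13},\qquad K=2^{81}.$$
No constant is optimised. A \emph{scale} is a number $r=2^j\leq\operatorname{diam}X$ with $j\geq0$ an integer. Scales are divided into $13$ \emph{classes} according to $j$ modulo $13$. Two scales in one class thus differ by a factor of at least $M$.

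A \emph{level} is an integer $t$ with $\eps/2\leq2^t\leq25k$. Let $\tau=O(\log k)$ be the number of levels. The \emph{growth} of a point $x$ at scale $r$ is
$$g(x,r)=\log\frac{\mu(B(x,25r))}{\mu(B(x,\eps r))}.$$
By \eqref{eq:linear}, we have $g(x,r)\leq\log(25k/\eps)\leq\tau$.

An \emph{$r$-pair} is a pair of points $x,y$ with $r\leq d(x,y)\leq3r$. It is \emph{expanding} if $g(x,r)\geq40$ or $g(y,r)\geq40$, and \emph{steady} otherwise.

\begin{observation}\label{obs:level}
For every steady $r$-pair $x,y$, there is a level $t$ such that
\begin{equation}\label{eq:site}
\mu(B(x,\eps r))\geq2^tr,\qquad\mu(B(y,\eps r))\geq2^tr,\qquad\mu(B(x,25r))\leq K2^tr.
\end{equation}
\end{observation}

\begin{proof}
Choose $t$ such that the smaller of the first two measures lies in $[2^tr,2^{t+1}r)$. It is a level by \eqref{eq:linear}. The third inequality follows from
$$\mu(B(x,25r))\leq2^{40}\mu(B(x,\eps r))\leq2^{40}\mu(B(y,25r))\leq2^{80}\mu(B(y,\eps r)).\qedhere$$
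\end{proof}

\section{Separating expanding pairs}\label{sec:expanding}

Let $0<\delta\leq1/8$, to be chosen in \cref{sec:coro}. For each scale $r$, fix a maximal set $Y_r\subseteq X$ of points at pairwise distance more than $\delta r$. This section proves the following.

\begin{proposition}\label{prop:expanding}
There is a family of $O(\log(k/\delta))$ $1$-Lipschitz functions on $X$ such that, for every scale $r$ and every expanding $r$-pair $x,y\in Y_r$, the sum of $|f(x)-f(y)|$ over the family is at least $2^{-16}r$.
\end{proposition}

It suffices to treat one class of scales. All scales in this section belong to this class.

\subsection{Collapsing heavy balls}

Let $t$ be a level and $\rho$ a scale. A ball $B(z,25\rho)$ is a \emph{$t$-heavy ball of scale $\rho$} if its measure is at least $2^t\rho$. For a scale $r$, let $d_{t,r}$ be obtained from $d$ by collapsing all $t$-heavy balls of scale less than $r$. Let $A_{t,r}$ be the union of the balls $B(z,r)$ such that $B(z,25r)$ is $t$-heavy. Given a set $U\subseteq X$, define
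$$f^U_{t,r}(z)=\min\bigl(r,\ d_{t,r}(z,X\setminus(U\cap A_{t,r}))\bigr),\qquad F^U_r(z)=\min\Bigl(r,\ \sum_tf^U_{t,r}(z)\Bigr).$$
The sum is over all levels, and the distance to the empty set is infinite. Note that $F^U_r$ takes values in $[0,r]$ and vanishes outside $U$.

\begin{lemma}\label{lem:lip}
For any choice of a set $U_r$ for each scale $r$, the function $\sum_rF^{U_r}_r$ is $(\tau+2)$-Lipschitz.
\end{lemma}

\begin{proof}
Let $z,w\in X$. The scales $r<d(z,w)$ contribute at most $\sum r\leq2d(z,w)$ to the difference between the values at $z$ and $w$.

Fix a level $t$, and suppose that $f^{U_r}_{t,r}(z)\neq f^{U_r}_{t,r}(w)$ for some scale $r\geq d(z,w)$. Then $z$ or $w$ lies in $A_{t,r}$, so both lie in a $t$-heavy ball of scale $r$. It follows that $d_{t,r'}(z,w)=0$ for all $r'>r$. Hence each level contributes at no more than one scale $r\geq d(z,w)$, and its contribution is at most $d(z,w)$.
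\end{proof}

\begin{lemma}\label{lem:height}
Suppose that $g=g(x,r)\geq40$, and let $s=r/(64g)$. If $B(x,s)\subseteq U$, then $F^U_r(x)\geq r/384$.
\end{lemma}

\begin{proof}
At least $g/2-1\geq g/3$ integers $t$ satisfy
$$2^{g/2}\mu(B(x,\eps r))\leq2^tr\leq\mu(B(x,25r)),$$
and they are levels by \eqref{eq:linear}. It suffices to show that $f^U_{t,r}(x)\geq s/2$ for each of them. Since $B(x,s)\subseteq U\cap A_{t,r}$, we only need to show that a path which starts at $x$ and stops at its first vertex outside $B(x,s)$ has collapsed length at least $s/2$.

Each free edge of the path has both ends in a $t$-heavy ball of scale at most $r/M$. This ball meets $B(x,s)$, so it is contained in $B(x,s+50r/M)\subseteq B(x,\eps r)$. Apply Vitali's lemma to these balls, and let $\rho_1,\rho_2,\dots$ be the scales of the disjoint balls obtained. Comparing measures gives $\sum_j\rho_j\leq2^{-g/2}r$.

Map each edge $uv$ of the path to the interval between $d(x,u)$ and $d(x,v)$. These intervals cover $[0,s]$. Those of the free edges are covered by intervals of lengths $150\rho_j$, one for each enlarged ball. The other edges thus have total length at least $s-150\cdot2^{-g/2}r$. This is at least $s/2$ because $g\geq40$.
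\end{proof}

\subsection{Choosing the sets}

\begin{proof}[Proof of \cref{prop:expanding}]
Choose an integer $m=O(\log(k/\delta))$ such that $m\geq4\tau$ and $e\cdot e^{-m/128}(16k/\delta)^2\leq1$. We choose sets $U_{r,i}$ for $1\leq i\leq m$, going through the scales in decreasing order. Write $F_{r,i}=F_r^{U_{r,i}}$.

Fix $r$, and suppose that the larger scales have been treated. Let $\rho_i=r/8+ir/(8m)$. Independently for all $i$ and all $w\in X$, draw an exponential variable of rate $\mu(w)$, the \emph{$i$-clock} of $w$, and a uniform bit, the \emph{$i$-bit} of $w$. The \emph{$i$-centre} of a point $z$ is the point of $B(z,\rho_i)$ with the smallest $i$-clock. Let $U_{r,i}$ be the set of points whose $i$-centre has $i$-bit $1$.

Consider an expanding $r$-pair $x,y\in Y_r$, named so that $g=g(x,r)\geq40$. Let $s=r/(64g)$ and
$$a_i=\sum_{r'>r}\bigl(F_{r',i}(x)-F_{r',i}(y)\bigr).$$
The numbers $a_i$ are already fixed. The index $i$ is \emph{successful} for the pair if
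\begin{enumerate}
\item all points of $B(x,s)$ have the same $i$-centre,
\item the $i$-centre of $y$ has $i$-bit $0$, and
\item the $i$-centre of $x$ has $i$-bit $0$ if $|a_i|\geq r/768$, and $i$-bit $1$ otherwise.
\end{enumerate}
By \cref{lem:height}, a successful index satisfies $|a_i+F_{r,i}(x)-F_{r,i}(y)|\geq r/768$.

\begin{claim}
With probability at least $1-e^{-m/128}$, at least $m/32$ indices are successful.
\end{claim}

\begin{claimproof}
The intervals $(\rho_i-s,\rho_i+s]$ lie in $[\eps r,25r]$, and each real number belongs to at most $m/(4g)+1$ of them. Therefore
$$\sum_{i=1}^m\log\frac{\mu(B(x,\rho_i+s))}{\mu(B(x,\rho_i-s))}\leq\Bigl(\frac{m}{4g}+1\Bigr)g\leq\frac m2.$$
So the ratio is at most $2$ for at least $m/2$ indices. For such an index, the smallest $i$-clock of $B(x,\rho_i+s)$ belongs to a point of $B(x,\rho_i-s)$ with probability at least $1/2$. This implies the first condition. The $i$-centres of $x$ and $y$ are distinct since $\rho_i\leq r/4$. Given the clocks, the other two conditions thus hold with probability $1/4$. The indices are independent and the expected number of successes is at least $m/16$, so Chernoff's bound applies.
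\end{claimproof}

The event of the claim only depends on variables of points in $B(x,r/2)\cup B(y,r/2)$. If the event of another $r$-pair shares one of these variables, then that pair lies in $B(x,7r)$. The balls of radius $\delta r/2$ around the points of $Y_r\cap B(x,7r)$ are disjoint and contained in $B(x,8r)$. By \eqref{eq:linear}, there are at most $16k/\delta$ such points. The local lemma now gives an outcome in which every expanding $r$-pair of $Y_r$ has at least $m/32$ successful indices. We fix this outcome and move to the next scale.

Finally, let $f_i=\frac{1}{\tau+2}\sum_rF_{r,i}$, which is $1$-Lipschitz by \cref{lem:lip}. For a pair at scale $r$, the smaller scales change $\sum_{r'}(F_{r',i}(x)-F_{r',i}(y))$ by at most $2r/M\leq r/1536$. Hence
$$\sum_{i=1}^m|f_i(x)-f_i(y)|\geq\frac{m}{32}\cdot\frac{r}{1536(\tau+2)}\geq2^{-16}r.\qedhere$$
\end{proof}

\section{Separating steady pairs}\label{sec:steady}

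Steady pairs can occur at every location and every scale, as they do in a path. We cannot afford a new function for each of them, so one function must serve many scales.

In this section, we fix a level $t$ and a class of scales. A \emph{site} is a triple $P=(x_P,y_P,r_P)$, where $r_P$ is a scale of this class and $x_P,y_P$ is an $r_P$-pair satisfying \eqref{eq:site}. We prove the following statement, whose constants do not depend on $k$.

\begin{proposition}\label{prop:steady}
There is a family of $O(1)$ functions on $X$, each $O(1)$-Lipschitz, such that every site $Q$ satisfies $|f(x_Q)-f(y_Q)|\geq r_Q/20$ for some $f$ in the family.
\end{proposition}

It is convenient to have continuous paths. Let $\hX$ be the metric graph obtained by joining every two points $u,v\in X$ by an edge of length $d(u,v)$. It contains $X$ isometrically, and we also write $d$ for its metric. For a site $P$, let $|P|=d(x_P,y_P)$, and let $aP$ denote the closed ball of $\hX$ with centre $x_P$ and radius $ar_P$. We view $\nu=2^{-t}\mu$ as a measure on $\hX$. Then \eqref{eq:site} says that $\nu(25P)\leq Kr_P$, and that the balls of radius $\eps r_P$ around the \emph{ends} $x_P,y_P$ have measure at least $r_P$.

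We will repeatedly use that $r_Q<r_P$ implies $r_Q\leq r_P/M$. In that case, for $b\leq25$, if $bQ$ meets $aP$ then $bQ\subseteq(a+1)P$. We also need the absolute constants
$$H=384K,\quad L_0=2508H^2K^2,\quad A=134HK^2,\quad L_1=24HA,\quad L=L_0+L_1+2K^2.$$

\subsection{Selecting sites}

To each site $P$, we associate the $1$-Lipschitz function
$$h_P(z)=\max\bigl(0,\ |P|-d(x_P,z)\bigr)$$
on $\hX$. It vanishes outside $3P$, and $h_P(x_P)-h_P(y_P)=|P|$.

We go through the sites in order of non-increasing scale, and \emph{select} some of them. Let $n_a(Q,r)$ be the number of selected sites $S$ with $r_Q<r_S<r$ and $x_Q\in aS$. This number is final when we reach $Q$. A previously selected site $P$ \emph{serves} $Q$ if
$$|h_P(x_Q)-h_P(y_Q)|\geq|Q|/8\qquad\text{and}\qquad n_6(Q,r_P)\leq L_0.$$
If no previously selected site serves $Q$, then we select $Q$ and say that it serves itself. The two displayed conditions also hold in that case, with $P=Q$.

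\begin{lemma}\label{lem:overlap}
For every $z\in\hX$ and every scale $r$, at most $K^2$ selected sites $S$ of scale $r$ satisfy $z\in9S$.
\end{lemma}

\begin{proof}
Let $S_0$ be one of these sites. Among all their ends, take a maximal set $Z$ of points at pairwise distance more than $2\eps r$. The balls of radius $\eps r$ around the points of $Z$ are disjoint and lie in $25S_0$, so $|Z|\leq K$. Assign to each end a point of $Z$ at distance at most $2\eps r$.

Suppose that two sites $S,S'$ receive the same ordered pair of points, with $S$ selected first. Then $h_S(x_{S'})-h_S(y_{S'})\geq|S|-8\eps r\geq|S'|/8$ and $n_6(S',r)=0$. So $S$ serves $S'$, which contradicts the selection of $S'$.
\end{proof}

\subsection{Counting sites along a path}

A path $\gamma:[0,\ell]\to\hX$, parameterised by arc length, is \emph{taut} if $|a-b|\leq H\,d(\gamma(a),\gamma(b))$ for all $a,b$. The next lemma says that a typical point of a taut path is close to a bounded number of selected sites, over all scales together.

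\begin{lemma}\label{lem:packing}
Let $\gamma$ be a taut path of length $\ell$. Let $\mathcal{R}$ be the set of selected sites $Q$ such that $r_Q\leq\ell$ and $7Q$ meets $\gamma$. Then $\sum_{Q\in\mathcal{R}}r_Q\leq A\ell$.
\end{lemma}

\begin{proof}
Let $W$ denote the sum. A site $Q\in\mathcal{R}$ is \emph{stray} if one of its ends is at distance more than $2\eps r_Q$ from $\gamma$.

\begin{claim}\label{cl:stray}
The scales of the stray sites sum to at most $K^3\ell$.
\end{claim}

\begin{claimproof}
For a stray site $Q$, let $B_Q\subseteq4Q$ be the ball of radius $\eps r_Q$ around such an end. The distance from any point of $B_Q$ to $\gamma$ lies in $(\eps r_Q,11r_Q]$. As $11/M<\eps$, the balls $B_Q$ of different scales are disjoint. By \cref{lem:overlap}, no point lies in more than $K^2$ of them. The sum in the claim is thus at most $K^2\nu(\bigcup_{Q\in\mathcal{R}}8Q)$.

Apply Vitali's lemma to the balls $8Q$ with $Q\in\mathcal{R}$. Each ball $8S$ obtained contains a subpath of $\gamma$ of length $r_S$, since $\gamma$ meets $7S$ and $r_S\leq\ell$. Hence $\sum_Sr_S\leq\ell$, and the union has measure at most $\sum_S\nu(25S)\leq K\ell$.
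\end{claimproof}

For every other $Q\in\mathcal{R}$, choose $a_Q,b_Q$ such that $\gamma(a_Q)$ and $\gamma(b_Q)$ are within distance $2\eps r_Q$ of $x_Q$ and $y_Q$, respectively. Let $I_Q$ be the closed interval between $a_Q$ and $b_Q$. Its length satisfies $\frac34|Q|\leq|I_Q|\leq4Hr_Q$.

Go through these sites in order of selection. \emph{Keep} $Q$ if $I_Q$ contains no endpoint of the interval of a previously kept site. Let $W'$ be the sum of $|Q|$ over the kept sites.

\begin{claim}\label{cl:kept}
The scales of the sites of $\mathcal{R}$ that are not stray sum to at most $33HK^2W'$.
\end{claim}

\begin{claimproof}
Fix $p\in[0,\ell]$ and a scale $\rho$. If $r_Q=\rho$ and $p\in I_Q$, then $|a_Q-p|\leq4H\rho$. Cover this range of parameters by $8H$ subintervals of $[0,\ell]$ of length at most $\rho$. If $a_Q$ lies in one of them, then $\gamma$ maps its midpoint within distance $\rho$ of $x_Q$. By \cref{lem:overlap}, there are at most $8HK^2$ such sites $Q$.

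Charge each site that is not kept to an earlier kept site $P$ such that its interval contains an endpoint of $I_P$. Summing over the two endpoints and the scales $\rho\leq r_P$, the scales charged to $P$ add up to at most $32HK^2r_P$.
\end{claimproof}

A kept interval is contained in, or disjoint from, each earlier kept interval. So inclusion of intervals defines a forest on the kept sites, in which parents are selected before their children. A kept site $Q$ with parent $P$ is \emph{fast} if $|h_P(x_Q)-h_P(y_Q)|\geq|Q|/8$. Let $W''$ be the sum of $|Q|$ over the fast sites.

\begin{claim}\label{cl:slope}
$W'\leq2\ell+2W''$.
\end{claim}

\begin{claimproof}
Let $P$ be kept, and let $u_P$ be the length of the part of $I_P$ not covered by the intervals of its children. The function $h_P\circ\gamma$ is $1$-Lipschitz, and its values at the endpoints of $I_P$ differ by at least $|P|-4\eps r_P\geq\frac34|P|$. For a child $Q$, its values at the endpoints of $I_Q$ differ by at most $|h_P(x_Q)-h_P(y_Q)|+4\eps r_Q$. This is at most $\frac54|Q|$, and at most $\frac14|Q|$ if $Q$ is not fast. Hence
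$$\tfrac34|P|\leq u_P+\tfrac14\sum_{Q\text{ child of }P}|Q|+\sum_{Q\text{ fast child of }P}|Q|.$$
Summing over $P$ and using $\sum_Pu_P\leq\ell$ gives $\frac34W'\leq\ell+\frac14W'+W''$.
\end{claimproof}

\begin{claim}\label{cl:fast}
$W''\leq19HW/L_0$.
\end{claim}

\begin{claimproof}
Let $Q$ be fast, with parent $P$. Since $Q$ was selected, $P$ does not serve it. So there are more than $L_0$ selected sites $S$ with $r_Q<r_S<r_P$ and $x_Q\in6S$. They satisfy $7Q\subseteq7S$, and thus belong to $\mathcal{R}$. Charge $|Q|$ to each of them.

If $Q$ charges $S$, then all proper ancestors of $Q$ have scale greater than $r_S$, and do not charge $S$. The sites charging $S$ therefore have disjoint intervals. The endpoints of these intervals are mapped into $7S$. As $\gamma$ is taut, their total length is at most $14Hr_S$. So $S$ receives at most $\frac43\cdot14Hr_S\leq19Hr_S$.
\end{claimproof}

The four claims give
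$$W\leq K^3\ell+33HK^2\bigl(2\ell+38HW/L_0\bigr)\leq67HK^2\ell+W/2,$$
and so $W\leq A\ell$.
\end{proof}

We deduce that deeply nested sites cannot cover most of a path across a larger site. The path is no longer assumed to be taut.

\begin{lemma}\label{lem:crossing}
Let $S$ be a selected site, and let $\Gamma$ be a path in $7S$ whose endpoints are at distance at least $r_S$. Let $\mathcal{D}$ be a set of selected sites $R$ with $n_5(R,r_S)\geq L_1$. Then the part of $\Gamma$ outside $\bigcup_{R\in\mathcal{D}}8R$ has length at least $r_S/4$.
\end{lemma}

\begin{proof}
Let $\lambda$ be this length. Every $R\in\mathcal{D}$ has $r_R<r_S$. We may assume that every $8R$ meets $\Gamma$, and hence lies in $8S$. Vitali's lemma gives $\mathcal{D}'\subseteq\mathcal{D}$ such that the balls $8R$ with $R\in\mathcal{D}'$ are disjoint, and $E=\bigcup_{R\in\mathcal{D}'}24R$ contains $\bigcup_{R\in\mathcal{D}}8R$. Comparing measures gives $\sum_{R\in\mathcal{D}'}r_R\leq Kr_S$.

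Define the \emph{cost} of a path as its length outside $E$ plus $1/H$ times its length in $E$. Follow $\Gamma$, and on reaching a ball $24R$ with $R\in\mathcal{D}'$, go through its centre directly to the last point of $\Gamma$ in this ball. Each ball is used at most once. The resulting path joins the endpoints of $\Gamma$ and has cost at most $\lambda+48Kr_S/H=\lambda+r_S/8$.

Let $\gamma$ be a path of minimum cost with the same endpoints. It exists because $E$ is a finite union of segments of the finite metric graph $\hX$. Let $\ell\geq r_S$ be its length. A subpath of $\gamma$ costs at most the distance between its endpoints, and at least $1/H$ times its length. Hence $\gamma$ is taut.

Every point of $E$ lies in $6Q$ for at least $L_1$ selected sites $Q$ with $r_Q<r_S$. By tautness, $\gamma$ has length at most $12Hr_Q$ in $6Q$. By \cref{lem:packing}, the length of $\gamma$ in $E$ is therefore at most $12HA\ell/L_1=\ell/2$. So $\gamma$ has cost at least $\ell/2\geq r_S/2$, and $\lambda\geq r_S/4$.
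\end{proof}

\subsection{Flattening the functions}

Let $P$ be a selected site. A selected site $R$ is \emph{$P$-deep} if $n_5(R,r_P)\geq L$. Let $d_P$ be obtained from $d$ by collapsing the sets $4R\cap X$ for all $P$-deep sites $R$. An edge of $\hX$ with both ends in $4R$ lies in $8R$. We show that collapsing roughly preserves the distances from the sites served by $P$.

\begin{lemma}\label{lem:collapse}
Let $w$ be an end of a site $Q$ served by $P$. For every $v\in X$,
$$d(w,v)\leq r_Q/64+73K^2d_P(w,v).$$
\end{lemma}

\begin{proof}
Let $\rho=d(w,v)$. We may assume that $r_Q\leq64\rho$. Take a path realising $d_P(w,v)$, view it in $\hX$, and let $\Gamma$ be its initial part up to the first point at distance $\rho$ from $w$. Let $\mathcal{D}$ be the set of $P$-deep sites $R$ such that $8R$ meets $\Gamma$. Let $\lambda$ be the length of $\Gamma$ outside $\bigcup_{R\in\mathcal{D}}8R$. Then $\lambda\leq d_P(w,v)$, so it suffices to show that $\rho\leq73K^2\lambda$.

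A selected site $S$ is a \emph{candidate} if $r_S\leq\rho/16$ and $6S$ meets $\Gamma$.

\begin{claim}\label{cl:candidates}
For every $R\in\mathcal{D}$, at least $L_1+K^2$ candidates $S$ satisfy $r_S>r_R$ and $x_R\in5S$.
\end{claim}

\begin{claimproof}
At least $L$ selected sites $S$ satisfy $r_R<r_S<r_P$ and $x_R\in5S$. For each of them $8R\subseteq6S$, so $6S$ meets $\Gamma$. It remains to discard those with $r_S>\rho/16$.

The interval $(\rho/16,512\rho]$ contains at most one scale, which accounts for at most $K^2$ sites by \cref{lem:overlap}. If $r_S>512\rho$, then $r_S>r_Q$ and
$$d(x_Q,x_S)\leq3r_Q+\rho+8r_R+5r_S\leq193\rho+8r_R+5r_S\leq6r_S.$$
Such sites are counted by $n_6(Q,r_P)$, which is at most $L_0$.
\end{claimproof}

A candidate $S$ is \emph{maximal} if $8S$ is disjoint from $8S'$ for every candidate $S'$ of larger scale. Let $\Sigma$ be the sum of the scales of the maximal candidates. We bound $\lambda$ in two ways.

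First, if a candidate $S$ is not maximal, then $9S\subseteq9S'$ for a candidate $S'$ of larger scale. Together with \cref{cl:candidates}, this shows that the balls $9S$ with $S$ maximal cover $\bigcup_{R\in\mathcal{D}}8R$. The $1$-Lipschitz function $d(w,\cdot)$ maps $\Gamma$ onto $[0,\rho]$, and maps these balls into a set of Lebesgue measure at most $18\Sigma$. Therefore
\begin{equation}\label{eq:first}
\lambda\geq\rho-18\Sigma.
\end{equation}

Second, let $S$ be a maximal candidate. The path $\Gamma$ meets $6S$, and it leaves $7S$ because $14r_S<\rho$. So it has a subpath $\Gamma_S$ in $7S$ whose endpoints are at distance at least $r_S$. Consider $R\in\mathcal{D}$ such that $8R$ meets $\Gamma_S$. For each candidate $S'$ given by \cref{cl:candidates}, the ball $6S'$ meets $7S$, so $r_{S'}\leq r_S$ by maximality. At most $K^2$ of them have scale $r_S$. Hence $n_5(R,r_S)\geq L_1$.

By \cref{lem:crossing}, $\Gamma_S$ has length at least $r_S/4$ outside $\bigcup_{R\in\mathcal{D}}8R$. By maximality and \cref{lem:overlap}, each point lies in at most $K^2$ of the balls $7S$ with $S$ maximal. Thus $\Sigma\leq4K^2\lambda$, and \eqref{eq:first} gives $\rho\leq(1+72K^2)\lambda$.
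\end{proof}

We now replace $h_P$ by a function that is Lipschitz for $d_P$, using McShane's extension formula with some slack. For $z\in X$, let
$$f_P(z)=\max\Bigl(0,\ \max_{Q,w}\bigl(h_P(w)-r_Q/64-73K^2d_P(w,z)\bigr)\Bigr),$$
where $Q$ ranges over the sites served by $P$, and $w$ over the ends of $Q$.

\begin{lemma}\label{lem:flat}
The functions $f_P$, for $P$ selected, have the following properties.
\begin{enumerate}
\item Each $f_P$ is $73K^2$-Lipschitz, takes values in $[0,3r_P]$, and vanishes outside $3P$.
\item If $P$ serves $Q$, then $|f_P(x_Q)-f_P(y_Q)|\geq r_Q/10$.
\item For every $Z\subseteq X$, there are fewer than $L+2K^2$ selected sites $P$ such that $r_P\geq\operatorname{diam}Z$ and $f_P$ is not constant on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f_P$ is $73K^2$-Lipschitz for $d_P$, and hence for $d$. By \cref{lem:collapse}, each term of the inner maximum is at most $h_P(w)-d(w,z)\leq h_P(z)$. So $0\leq f_P\leq h_P$, which proves the first property.

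If $P$ serves $Q$, then $h_P-r_Q/64\leq f_P\leq h_P$ at both ends of $Q$. The second property follows from $1/8-1/64\geq1/10$.

For the third property, suppose that there are at least $L+2K^2$ such sites. For each of them, say $S$, the set $Z$ meets $3S$ and so lies in $4S$. Let $R$ and $P$ be two of them, of smallest and largest scale respectively. By \cref{lem:overlap}, at least $L$ of the sites $S$ satisfy $r_R<r_S<r_P$, and for these $x_R\in5S$. Thus $R$ is $P$-deep. Since $Z\subseteq4R$, the pseudometric $d_P$ vanishes on $Z$. So $f_P$ is constant on $Z$, a contradiction.
\end{proof}

\subsection{Assigning coordinates}

\begin{proof}[Proof of \cref{prop:steady}]
Two distinct selected sites $P,P'$ with $r_P\leq r_{P'}$ are in \emph{conflict} if
\begin{itemize}
\item $r_P=r_{P'}$ and $x_P\in9P'$, or
\item $r_P<r_{P'}$ and $f_{P'}$ is not constant on $6P\cap X$.
\end{itemize}
By \cref{lem:overlap} and the third property in \cref{lem:flat}, each site is in conflict with fewer than $L+3K^2$ sites selected before it. We colour the selected sites greedily with $L+3K^2$ colours, so that sites in conflict get different colours. For each colour, let $f$ be the sum of the functions $f_P$ of this colour.

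The terms of $f$ of a given scale $\rho$ have disjoint supports, so their sum takes values in $[0,3\rho]$. Let $z,w\in X$. The scales less than $d(z,w)$ contribute at most $6d(z,w)$ to $|f(z)-f(w)|$. By \cref{lem:flat}, the other scales contribute at most $(L+2K^2)\cdot73K^2d(z,w)$. Hence $f$ is $O(1)$-Lipschitz.

Now let $Q$ be a site, let $P$ serve $Q$, and let $f$ be the function of the colour of $P$. Suppose that a selected site $P'\neq P$ satisfies $r_{P'}\geq r_Q$ and $f_{P'}(x_Q)\neq f_{P'}(y_Q)$. Each of $3P$ and $3P'$ contains an end of $Q$, so both ends lie in $6P\cap6P'$. It follows that $P$ and $P'$ are in conflict, and $f_{P'}$ is not a term of $f$. Apart from $f_P$, only terms of scale less than $r_Q$ can thus differ at the ends of $Q$. We conclude that
$$|f(x_Q)-f(y_Q)|\geq r_Q/10-6r_Q/M\geq r_Q/20.\qedhere$$
\end{proof}

\section{The embedding theorem and its corollaries}\label{sec:coro}

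\begin{proof}[Proof of \cref{thm:main}]
Take the functions of \cref{prop:expanding}. Add those of \cref{prop:steady} for every level and every class of scales, rescaled to be $1$-Lipschitz. We obtain $N\leq C\log(k/\delta)$ functions $f_i$, where $C$ is an absolute constant. By the two propositions and \cref{obs:level}, there is an absolute constant $c>0$ such that
$$\sum_i|f_i(x)-f_i(y)|\geq cr\qquad\text{for every scale $r$ and every $r$-pair }x,y\in Y_r.$$
Choose $\delta=c'/k$, where the absolute constant $c'>0$ is small enough that $\delta\leq1/8$ and $4C\delta\log(k/\delta)\leq c$ for all $k\geq2$. Then $N=O(\log k)$.

Let $z,w\in X$ be distinct. If $d(z,w)<5/4$, then $z,w$ is a $1$-pair of $Y_1=X$, and we set $r=1$. Otherwise, choose a scale $r$ with $5r/4\leq d(z,w)<5r/2$. There are points of $Y_r$ within distance $\delta r$ of $z$ and of $w$, and they form an $r$-pair. In both cases,
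$$\sum_i|f_i(z)-f_i(w)|\geq cr-2N\delta r\geq cr/2\geq c\,d(z,w)/5.$$
It remains to repeat each function $\lceil5/c\rceil$ times.
\end{proof}

For the map $f=(f_1,\dots,f_N)$ of \cref{thm:main} and every $1\leq p\leq\infty$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
N^{1/p-1}d(x,y)\leq\|f(x)-f(y)\|_p\leq N^{1/p}d(x,y).
\end{equation}
So $f$ has distortion at most $N$.

\begin{proof}[Proof of \cref{thm:graphs}]
Give each vertex weight $1$. As $G$ is connected, $|B(x,r)|\geq\min(\lfloor r\rfloor+1,|V(G)|)$, which is at least $r$ when $r\leq\operatorname{diam}G$. For $r\geq1$, we have $|B(x,r)|\leq(2k+1)r$. Hence $G$ is a $(2k+1)$-linear space, and we apply \cref{thm:main} and \eqref{eq:holder}.
\end{proof}

To recover the bounds for an arbitrary $n$-point metric space, scale it to have minimum distance $1$, and let $D$ be its diameter. Attach to each point a path of $\lceil D\rceil$ unit edges. The new space has diameter at most $3\lceil D\rceil$. A ball of radius $r$ has at least $\min(r,\lceil D\rceil)$ points, and at most $n(2r+1)$. With weight $3$ on every point, the space is $9n$-linear.

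Since the bounds do not depend on the number of points, they also pass to limits.

\begin{corollary}\label{cor:ahlfors}
Let $X$ be a bounded metric space with a Borel measure $\mu$ such that $r\leq\mu(B(x,r))\leq kr$ for all $x\in X$ and $0<r\leq\operatorname{diam}X$. For every $1\leq p\leq\infty$, the space $X$ embeds into $\ell_p^{O(\log k)}$ with distortion $O(\log k)$.
\end{corollary}

\begin{proof}
For small $\eta>0$, let $Y$ be a maximal set of points at pairwise distance more than $\eta$, and let $x\in Y$. Comparing measures, $|Y\cap B(x,r)|$ is at most $4kr/\eta$ for $r\geq\eta$, and at least $r/(2k\eta)$ for $r\leq\operatorname{diam}X$. With distances divided by $\eta$ and weights $2k$, the set $Y$ is thus an $8k^2$-linear space.

Apply \cref{thm:main}, undo the scaling, and extend the $N=O(\log k)$ functions to $1$-Lipschitz functions on $X$. Translate them to vanish at a fixed point. They satisfy $\sum_i|f_i(x)-f_i(y)|\geq d(x,y)-2(N+1)\eta$ on $X$. As $X$ is totally bounded, they converge along some sequence $\eta\to0$ by the Arzel\`a--Ascoli theorem. The limit satisfies \eqref{eq:holder}.
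\end{proof}

\section{Lower bounds}\label{sec:lower}

The optimality of \cref{thm:graphs} follows from the known lower bounds for expanders \cite{LLR,Matousek,ABN}. We include the short argument.

\begin{proposition}\label{prop:lower}
Fix $1\leq p<\infty$. For every large $k$, there is a graph of bandwidth at most $k$ whose embeddings into $\ell_p$ all have distortion $\Omega(\log k)$. Moreover, those of distortion $O(\log k)$ have dimension $\Omega(\log k)$.
\end{proposition}

\begin{proof}
Let $G$ be a cubic expander on $n$ vertices, with $k/2\leq n\leq k$. Then $\bw(G)\leq k$. Let $f:V(G)\to\ell_p^N$ be non-contracting and $\Delta$-Lipschitz. By the Poincar\'e inequality for expanders \cite{Matousek}, the average of $\|f(u)-f(v)\|_p$ over all pairs $u,v$ is at most $C_p\Delta$, where $C_p$ does not depend on $n$. So half of the vertices are mapped into one ball of radius $2C_p\Delta$.

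Let $r=\frac12\log n$. A ball of $G$ of radius $r$ has at most $3\sqrt n$ vertices. This half therefore contains at least $\sqrt n/6$ vertices at pairwise distance more than $r$. Two of them already give $4C_p\Delta\geq r$. Comparing volumes in $\ell_p^N$ gives $(1+4C_p\Delta/r)^N\geq\sqrt n/6$, which proves the second statement.
\end{proof}

We have not determined the dependence on $p$ when $p$ grows with $k$. For $n$-point spaces, the optimal distortion into $\ell_p$ is $\Theta(1+(\log n)/p)$ \cite{Matousek}.

\begin{opquestion}
Does every $k$-linear space embed into $\ell_p$ with distortion $O(1+(\log k)/p)$?
\end{opquestion}

\end{document}
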